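\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\fix}{\mathrm{fix}}
\newcommand{\Sym}{{\wedge}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\by}{\mathbf{y}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[On the growth of isometry-invariant geodesics]{On the growth of isometry-invariant geodesics\\ on rationally hyperbolic manifolds}
\author{Claude}
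\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $I$ be an arbitrary isometry of a closed, simply connected, rationally hyperbolic Riemannian manifold. We show that $I$ fixes a definite proportion of the rational homotopy, and that the homology of the space of $I$-invariant curves grows exponentially, at exactly the rate of the homotopy groups of the manifold. Consequently, every non-degenerate isometry has exponentially many invariant geodesics.
\end{abstract}

\maketitle

\begin{quote}
\begin{footnotesize}
\tableofcontents
\end{footnotesize}
\end{quote}

\section{Introduction}

Let $I$ be an isometry of a closed Riemannian manifold $(M,g)$. A unit speed geodesic $\gamma:\R\to M$ is \textbf{$I$-invariant}, with \textbf{shift} $\tau>0$, if $I(\gamma(t))=\gamma(t+\tau)$ for all $t$. For $I=\id$ these are the closed geodesics. For a deck transformation they are the lifts of the closed geodesics in a given free homotopy class of the quotient. Grove \cite{Grove73,Grove74} studied them as the critical points of the energy on the space $\Lambda(M;I)$ of paths $\zeta:[0,1]\to M$ with $\zeta(1)=I(\zeta(0))$.

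Most results on their number say that it is infinite. Following Gromoll and Meyer \cite{GM}, Grove and Tanaka \cite{GT,Tanaka} proved this when $M$ is simply connected and the Betti numbers of $\Lambda(M;I)$ are unbounded. Mazzucchelli \cite{Maz14} proved it for isometries homotopic to the identity on products $M_1\times M_2$ with $b_1(M_1)\neq0$ and $\dim M_2\geq2$, and infinite abelian fundamental groups were then treated in \cite{Maz15,MM}. For $I=\id$, the recent preprints \cite{OpenAI,CDZ} treat the spheres and the other simply connected compact rank-one symmetric spaces. Here we ask how fast the number of invariant geodesics grows.

A closed simply connected manifold $M$ is \textbf{rationally hyperbolic} if $\pi_*(M)\otimes\Q$ is infinite dimensional. This is the typical case: it holds, for instance, as soon as the sum of the Betti numbers exceeds $2^{\dim M}$. The number
\[
\alpha=\alpha(M):=\limsup_{i\to\infty}\tfrac1i\log\rank\pi_i(M)
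\]
then satisfies $0<\alpha<\infty$, see \cite{FH} and \cite[Sections~32--33]{FHT}. Grove and Halperin \cite{GH} proved that every isometry of a rationally hyperbolic manifold has infinitely many invariant geodesics.

For $I=\id$, Gromov \cite{Gromov} and Ballmann and Ziller \cite{BZ} bounded the number of closed geodesics of a bumpy metric from below in terms of the Betti numbers of the free loop space. Gromov expected these to grow exponentially for almost all manifolds, and Vigu\'e-Poirrier \cite{Vigue} conjectured that they do for every rationally hyperbolic space. The literature establishes this for wedges of spheres, non-trivial connected sums, coformal spaces, highly connected manifolds, and various spaces built by inert cell attachments \cite{Vigue,Lam1,Lam2,FHT13,FHT17,BB,HT,Chenery}.

A general isometry presents a further obstacle. By a theorem of Grove, Halperin and Vigu\'e-Poirrier \cite{GHV}, the rational homology of $\Lambda(M;I)$ only sees the subgroup $\pi_*(M)^I$ of classes fixed by $I$. This subgroup could a priori be much thinner than $\pi_*(M)$, and in general it is not the homotopy of a finite complex. Our main result is that it is never thinner, and that the growth rate of the homology is the same for all isometries.

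\begin{thm}\label{t:main}
Let $I$ be any isometry of a closed, simply connected, rationally hyperbolic Riemannian manifold $(M,g)$. There are constants $C,\epsilon>0$ such that, for all sufficiently large $n$,
\begin{gather}
\rank\pi_n(M)\leq C\sum_{|j|\leq C}\rank\pi_{n+j}(M)^I,\label{e:homotopy}\\
e^{\alpha n-n^{1-\epsilon}}\leq\sum_{i\leq n}\dim\HH_i(\Lambda(M;I);\Q)\leq n^Ce^{\alpha n}.\label{e:homology}
\end{gather}
\end{thm}

The proof applies equally to a periodic homeomorphism of a simply connected, rationally hyperbolic finite complex. The special case $I=\id$ of \eqref{e:homology} therefore gives Vigu\'e-Poirrier's conjecture for finite complexes.

Call $I$ \textbf{non-degenerate} if, for every invariant geodesic $\gamma$ and every shift $\tau$ of $\gamma$, the only Jacobi fields with $I_*Y(t)=Y(t+\tau)$ are the multiples of $\dot\gamma$. Let $N_I(T)$ be the number of geometrically distinct $I$-invariant geodesics that have a shift $\tau\leq T$.

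\begin{thm}\label{t:geodesics}
For $(M,g)$ as in Theorem~\ref{t:main} there is $h>0$, depending only on $(M,g)$, such that every non-degenerate isometry $I$ satisfies $N_I(T)\geq e^{hT}$ for all sufficiently large $T$.
\end{thm}

\begin{cor}\label{c:classes}
Let $M$ be a closed manifold with finite fundamental group and rationally hyperbolic universal cover. For every bumpy metric on $M$, and in every free homotopy class of loops, the number of geometrically distinct closed geodesics grows at least exponentially with the length.
\end{cor}

Theorem~\ref{t:main} needs no assumption on the metric. Non-degeneracy is used only to pass from homology to geodesics. We do not prove Theorem~\ref{t:geodesics} without it, since a single degenerate geodesic can carry a large local homology.

Inequality \eqref{e:homotopy} is a quantitative form of the algebra behind Grove and Halperin's theorem. If it failed, we could choose elements of the homotopy Lie algebra one after another so that all their $I$-invariant multilinear brackets vanish. A theorem of Kreknin \cite{Kreknin} forces such elements to satisfy a solvability identity, and we show that this is incompatible with the finite depth of the Lie algebra. To obtain \eqref{e:homology} we split the model of $\Lambda(M;I)$ by word length. We compare the cohomology of each summand with its space of generators, and give the summands weights so large that the error in this comparison no longer matters.

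\subsection{Organization of the paper}
Section~\ref{s:prelim} collects the variational and algebraic background. Section~\ref{s:kreknin} estimates the fixed part of a periodic automorphism of a Lie algebra of finite depth. Section~\ref{s:growth} gives a criterion for the exponential growth of loop homology. The results stated above are proved in Section~\ref{s:proofs}.

\section{Preliminaries}\label{s:prelim}

\subsection{The variational setting}\label{s:variational}
We take $\Lambda(M;I)$ to be the Hilbert manifold of $W^{1,2}$ paths with $\zeta(1)=I(\zeta(0))$, and set $E(\zeta)=\int_0^1g(\dot\zeta,\dot\zeta)\,dt$. The following facts are in \cite{Grove73}. The function $E$ satisfies the Palais--Smale condition. Its critical points are the constant paths in $\fix(I)$, which form a non-degenerate critical manifold, and the paths $t\mapsto\gamma(\tau t)$ with $\gamma$ an invariant geodesic of shift $\tau$. The latter have energy $\tau^2$. The space $\Lambda(M;I)$ is homotopy equivalent, by the inclusion, to its analogue made of continuous paths, and its homotopy type only depends on the homotopy class of $I$.

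The closure of the group generated by $I$ is a compact abelian Lie group, hence the product of a torus and a finite group. In particular, $I$ is homotopic to an isometry of finite order.

\subsection{Minimal models}\label{s:models}
Coefficients are rational unless otherwise stated, and our reference is \cite{FHT}. For a graded vector space $F$ of finite type we write $F(t)=\sum_i\dim F^i\,t^i$. The symbol $\preceq$ denotes coefficientwise inequality of power series. The free graded commutative algebra on $V$ is $\Sym V=\bigoplus_k\Sym^kV$. By a \textbf{minimal algebra} we mean a minimal Sullivan algebra $(\Sym V,d)$ with $V=V^{\geq2}$ of finite type. We set $\bar V^i=V^{i+1}$.

The \textbf{loop model} of $(\Sym V,d)$, due to Vigu\'e-Poirrier and Sullivan \cite{VS}, is
\[
\cL(V)=(\Sym V\otimes\Sym\bar V,D),\qquad Dv=dv,\qquad D\bar v=-s(dv),
\]
where $s$ is the derivation with $sv=\bar v$ and $s\bar v=0$. It is the direct sum of the subcomplexes $\Sym V\otimes\Sym^k\bar V$. We call $k$ the \textbf{word length}.

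Let $(\Sym V,d)$ be the minimal model of a closed simply connected manifold $M$. Let $L=\pi_*(\Omega M)\otimes\Q$ be its homotopy Lie algebra, so that $L_i$ is dual to $\bar V^i$. We shall use three theorems.

\begin{itemize}
\item[(M1)] \emph{The mapping theorem} (\cite{FH}, \cite[Section~29]{FHT}). In every minimal algebra $(\Sym W,d)$ that is a quotient of $(\Sym V,d)$, all cocycles in $\Sym^{>\dim M}W$ are coboundaries.

\item[(M2)] \emph{The depth theorem} (\cite{FHJLT}, \cite[Section~35]{FHT}). The Lie algebra $L$ has \textbf{finite depth}, that is, $\mathrm{Ext}^m_{UL}(\Q,UL)\neq0$ for some $m\geq0$.

\item[(M3)] \emph{The model of the space of invariant curves} (\cite{GHV}). If $J$ is an isometry of finite order, there is a minimal algebra $(\Sym W,d)$ with $\dim W^i=\rank\pi_i(M)^J$ and $\HH^*(\Lambda(M;J))\cong\HH(\cL(W))$.
\end{itemize}

We recall where (M3) comes from. One can choose the model so that $J$ acts linearly on $V$, and $\Sym W$ is the quotient by the ideal generated by $(J-1)V$. The space $\Lambda(M;J)$ is the pull-back of $M^{[0,1]}\to M\times M$ by $(\id,J)$. It thus has a model $\Sym V\otimes\Sym\bar V$ whose differential has linear part $\bar v\mapsto(J-1)v$. This model maps onto the corresponding one for the identity of $\Sym W$, and the map is a quasi-isomorphism because its linear part is.

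\subsection{Minimal modules}
A \textbf{minimal module} over $(\Sym V,d)$ is a differential graded module $\cM=\Sym V\otimes F$, with $F=F^{\geq0}$ of finite type and $D(F)\subset\Sym^{\geq1}V\otimes F$.

We will repeatedly divide a complex by a cocycle, as in \cite{VS}. Let $\cM$ be a complex that is a free module over $\Sym(z)$, and suppose that $z$ commutes with the differential in the graded sense. If $|z|$ is even, $z\cM$ is a shifted copy of $\cM$. If $|z|$ is odd, it is a shifted copy of $\cM/z\cM$. The long exact sequence of the pair $z\cM\subset\cM$ gives
\begin{equation}\label{e:divide}
\dim\HH^i(\cM/z\cM)\leq\dim\HH^i(\cM)+
\begin{cases}
\dim\HH^{i+1-|z|}(\cM)&\text{for $|z|$ even},\\
\dim\HH^{i+1-|z|}(\cM/z\cM)&\text{for $|z|$ odd}.
\end{cases}
\end{equation}

\begin{lem}\label{l:module}
Every minimal module $\cM=\Sym V\otimes F$ satisfies
\[
\mathrm{(a)}\ \ \HH(\cM)(t)\preceq\HH(\Sym V)(t)\cdot F(t),\qquad
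\mathrm{(b)}\ \ F(t)\preceq\HH(\cM)(t)\cdot(\Sym\bar V)(t).
\]
\end{lem}

\begin{proof}
The spaces $\Sym V\otimes F^{\leq j}$ are submodules, with successive quotients $(\Sym V,d)\otimes F^j$. This gives (a).

For (b), let $v_1,v_2,\dots$ be a homogeneous basis of $V$, ordered by degree, and set $\cM_j=\cM/(v_1,\dots,v_j)\cM$. Each $v_j$ is a cocycle modulo the previous ones. By \eqref{e:divide}, the series $\HH(\cM_j)(t)$ is bounded by $\HH(\cM_{j-1})(t)$ times $1+t^{|v_j|-1}$ if $|v_j|$ is even, and times $(1-t^{|v_j|-1})^{-1}$ if $|v_j|$ is odd. The product of all these factors is $(\Sym\bar V)(t)$. In any bounded range of degrees, $\cM_j$ equals $(F,0)$ for large $j$.
\end{proof}

The ideal of $\cL(V)$ generated by $\bar V^{\leq N}$ is preserved by $D$. The quotient is the direct sum of the minimal modules $\Sym V\otimes\Sym^k(\bar V^{>N})$. We set
\begin{equation}\label{e:beta}
\beta^N_{i,k}:=\dim\HH^i\big(\Sym V\otimes\Sym^k(\bar V^{>N})\big).
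\end{equation}

\begin{lem}\label{l:transfer}
For all integers $N,n,k_0\geq0$,
\[
\sum_{i\leq n,\ k\leq k_0}\beta^N_{i,k}\leq\big(1+\dim\bar V^{\leq N}\big)^{k_0}\sum_{i\leq n}\dim\HH^i(\cL(V)).
\]
\end{lem}

\begin{proof}
Let $z_1,\dots,z_R$ be a homogeneous basis of $\bar V^{\leq N}$, ordered by degree. Each $z_j$ is a cocycle modulo the previous ones. Let $B_j(k)$ be the dimension of the cohomology of $\cL(V)/(z_1,\dots,z_j)$ in degrees $\leq n$ and word lengths $\leq k$. Since $z_j$ has word length $1$ and degree at least $1$, the exact sequences behind \eqref{e:divide} give
\[
B_j(k)\leq B_{j-1}(k)+B_{j-1}(k-1)\qquad\text{or}\qquad B_j(k)\leq B_{j-1}(k)+B_j(k-1),
\]
according to the parity of $|z_j|$. In both cases $B_j(k)\leq\sum_{l=0}^kB_{j-1}(l)$. Hence $B_R(k_0)\leq\binom{R+k_0}{k_0}B_0(k_0)\leq(1+R)^{k_0}B_0(k_0)$.
\end{proof}

\section{Kreknin's theorem for Lie algebras of finite depth}\label{s:kreknin}

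In this section $L=\bigoplus_{i\geq1}L_i$ is a complex graded Lie algebra, with the usual sign rule, of finite type and finite depth. We fix a degree-preserving automorphism $\sigma$ of $L$ with $\sigma^q=\id$. For $a\in\Z/q$, let $L^a$ be the eigenspace of $\sigma$ with eigenvalue $e^{2\pi ia/q}$. We call $a$ its \textbf{weight}. Weights add under brackets, and $L^0$ is the fixed subalgebra.

\subsection{Almost commuting sequences}
A Lie algebra of finite depth has no infinite dimensional abelian ideal \cite{FHJLT}. We need a version of this fact that involves only finitely many brackets for each element. As in the work of F\'elix, Halperin and Thomas on depth (see \cite{FHT09}), the point is that a homology class is carried by a finite dimensional subspace.

Given a finite set $B$ of homogeneous elements of $L$, a \textbf{word} of length $l$ is an operator $u=\ad b_1\circ\dots\circ\ad b_l$ with $b_i\in B$. The word of length $0$ is the identity.

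\begin{lem}\label{l:commuting}
There are a finite set $B$ of homogeneous elements of $L$ and an integer $m\geq0$ with the following property. No infinite sequence $w_1,w_2,\dots$ of non-zero homogeneous elements of strictly increasing degrees satisfies
\begin{equation}\label{e:commuting}
[uw_i,w_j]=0\qquad\text{for all $i<j$ and all words $u$ of length $\leq m$.}
\end{equation}
\end{lem}

\begin{proof}
Let $Q$ be the graded dual of the module $UL$. For a graded subalgebra $S\subset L$, let $\HH_*(S;Q)$ be the homology of the Chevalley--Eilenberg complex $\Sym(sS)\otimes Q$, where $s$ now denotes suspension. The dual of $\HH_m(L;Q)$ is $\mathrm{Ext}^m_{UL}(\C,UL)$. Hence, for some $m$, there is a cycle $c\in\Sym^m(sL)\otimes Q$ that is not a boundary. It lies in $\Sym^m(sB_0)\otimes Q$ for some finite dimensional graded subspace $B_0\subset L$. Set $B_{k+1}=B_k+[B_k,B_k]$, and let $B$ be a homogeneous basis of $B_m$. We assume that a sequence as in \eqref{e:commuting} exists, and prove that $c$ is a boundary.

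\emph{Step 1: $\HH_*(Z;Q)=0$ for every infinite dimensional abelian graded subalgebra $Z\subset L$.} By the Poincar\'e--Birkhoff--Witt theorem, $Q$ is a direct sum of shifted copies of the dual of $UZ$. Let $z_1,z_2,\dots$ be a homogeneous basis of $Z$, and let $C_j$ be the Chevalley--Eilenberg complex of $\C z_j$ with coefficients in the dual of $U(\C z_j)$. The complex of $Z$ with coefficients in the dual of $UZ$ is the direct limit of the complexes $C_1\otimes\dots\otimes C_j$. Each transition map is the tensor product with the augmentation, seen as a $0$-cycle of $C_{j+1}$. This cycle is a boundary, since up to sign it is obtained by letting $z_{j+1}$ act on the functional dual to $z_{j+1}$. So the transition maps vanish in homology.

\emph{Step 2.} For $0\leq k\leq m$, let $S_k$ be the subalgebra generated by all the elements $uw_i$ with $u$ of length $\leq k$. Then $S_k\subset S_{k+1}$ and $[B_m,S_k]\subset S_{k+1}$ for $k<m$. We claim that
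\begin{equation}\label{e:acyclic}
\HH_*(S_k;Q)=0,\qquad 0\leq k\leq m.
\end{equation}
Let $S_{k,n}$ be the subalgebra generated by those $uw_i$ with $i\leq n$. Set $z_j=[w_j,w_j]$ if this element is non-zero, and $z_j=w_j$ otherwise. By \eqref{e:commuting}, the span $Z_n$ of $\{z_j\mid j>n\}$ is abelian and commutes with $S_{k,n}$. It is thus an infinite dimensional central ideal of $S_{k,n}+Z_n$. Step~1 and the Hochschild--Serre spectral sequence give $\HH_*(S_{k,n}+Z_n;Q)=0$. As $n$ grows, these subalgebras increase to $S_k$, and \eqref{e:acyclic} follows.

\emph{Step 3.} Consider the semidirect product $L\ltimes L$ in which the first factor acts on the second by the adjoint action. It acts on $Q$ through the homomorphism $(x,y)\mapsto x+y$. Its Chevalley--Eilenberg complex is a double complex $\Sym(sL)\otimes\Sym(sL)\otimes Q$ with differential $\partial'+\partial''$. Here $\partial''$ is, up to sign, the differential of the second factor with coefficients in $Q$, and $\partial'$ lowers by one the length of the first factor. We construct chains
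\[
c_k\in\Sym^{m-k}(sB_k)\otimes\Sym^k(sS_k)\otimes Q,\qquad\partial'c_k=\partial''c_k=0,
\]
starting from $c_0=c$. Given $c_k$, by \eqref{e:acyclic} we have $c_k=\partial''b_k$ for some
\[
b_k\in\Sym^{m-k}(sB_k)\otimes\Sym^{k+1}(sS_k)\otimes Q.
\]
Set $c_{k+1}=-\partial'b_k$. For $k<m$ this chain lies in the required space, because $B_k+[B_k,B_k]\subset B_{k+1}$ and $S_k+[B_k,S_k]\subset S_{k+1}$. Moreover $\partial'c_{k+1}=0$ and $\partial''c_{k+1}=\partial'c_k=0$. For $k=m$ we get $c_{m+1}=0$. Since $c_k-c_{k+1}=(\partial'+\partial'')b_k$, the cycle $c$ is a boundary in the complex of $L\ltimes L$. Applying $(x,y)\mapsto x+y$, it is a boundary in the complex of $L$.
\end{proof}

Call an element \textbf{pure} if it lies in some $L^a_i$. Lemma~\ref{l:commuting} remains true if we replace the elements of $B$ by their components in the eigenspaces. From now on we fix $B$ and $m$ as in the lemma, with $B$ consisting of pure elements.

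\subsection{Kreknin's identity}
Define $\delta_0(x_1)=x_1$ and, with $h=2^f$,
\[
\delta_{f+1}(x_1,\dots,x_{2h})=\big[\delta_f(x_1,\dots,x_h),\delta_f(x_{h+1},\dots,x_{2h})\big].
\]
Kreknin's theorem (\cite{Kreknin}, see also \cite[Chapter~4]{Khukhro}) provides an integer $f_0=f_0(q)$ such that $\delta_{f_0}$ vanishes identically on every ordinary $\Z/q$-graded Lie algebra whose component of weight $0$ is trivial.

By a \textbf{multilinear bracket} of $y_1,\dots,y_r$ we mean an iterated bracket in which each $y_i$ occurs at most once. A single $y_i$ counts as such a bracket. Let $p_0:L\to L^0$ be the projection along the other eigenspaces.

\begin{lem}\label{l:kreknin}
Let $h=2^{f_0}$, and let $y_1,\dots,y_h$ be pure elements all of whose multilinear brackets are killed by $p_0$. Then $\delta_{f_0}(y_1,\dots,y_h)=0$.
\end{lem}

\begin{proof}
Let $\Gamma$ be the graded commutative algebra with generators $\xi_i$ of degree $-|y_i|$ and relations $\xi_i^2=0$. The elements $\xi_i\otimes y_i$ of $\Gamma\otimes L$ have degree $0$, so they generate an ordinary Lie algebra. It is graded by the weight and spanned by multilinear brackets, so its component of weight $0$ is trivial. By Kreknin's theorem,
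\[
0=\delta_{f_0}(\xi_1\otimes y_1,\dots,\xi_h\otimes y_h)=\pm\,\xi_1\cdots\xi_h\otimes\delta_{f_0}(y_1,\dots,y_h).\qedhere
\]
\end{proof}

\subsection{The size of the fixed subalgebra}

\begin{prop}\label{p:fixed}
There is a constant $C$ such that
\[
\dim L_n\leq C\sum_{|j|\leq C}\dim L^0_{n+j},\qquad\forall n\geq C.
\]
\end{prop}

\begin{proof}
Call a graded vector space, of finite type and bounded below, \textbf{small} if its dimensions satisfy the inequality claimed for $L$, for some $C$. The space $L^0$ and all finite dimensional spaces are small. Subspaces, quotients, extensions and degree shifts of small spaces are small. We assume that $L$ is not small and derive a contradiction.

A finite sequence $\by=(y_1,\dots,y_r)$ of pure elements is \textbf{admissible} if, for all words $u_1,\dots,u_r$ of length $\leq mf_0$, the projection $p_0$ kills every multilinear bracket of $u_1y_1,\dots,u_ry_r$. The empty sequence is admissible, and so is any subsequence of an admissible sequence.

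Let $\by$ be admissible. For a pure element $y$, the sequence $(\by,y)$ is admissible if and only if $y$ is killed by finitely many homogeneous linear maps $L\to L^0$. Each of these maps vanishes on all the eigenspaces but one. Their common kernel $A(\by)$ is therefore spanned by pure elements, and $L/A(\by)$ is small. If $\by'$ is a subsequence of $\by$, then $A(\by)\subset A(\by')$.

We define sets $\cD_f$ of multilinear expressions in $2^f$ variables. The set $\cD_0$ consists of the expression $x_1$. With $h=2^f$, the set $\cD_{f+1}$ consists of the expressions
\[
\big[u\,\phi(x_1,\dots,x_h),\ \psi(x_{h+1},\dots,x_{2h})\big],
\]
where $\phi,\psi\in\cD_f$ and $u$ is a word of length $\leq m$. By the Leibniz rule, the value of $\phi\in\cD_f$ on pure elements $y_1,\dots,y_h$ is a linear combination of terms $\delta_f(u_1y_1,\dots,u_hy_h)$, with words $u_i$ of length $\leq mf$. By Lemma~\ref{l:kreknin}, every $\phi\in\cD_{f_0}$ vanishes on all admissible sequences. This contradicts the case $f=f_0$ of the following statement, which we now prove for all $f$.

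\begin{itemize}
\item[$(P_f)$] For every admissible sequence $\ba$ there are $\phi\in\cD_f$ and a sequence $\by$ of length $2^f-1$ such that $(\ba,\by)$ is admissible and the space $\phi\big(\by,A(\ba,\by)\big)$ is not small.
\end{itemize}

Statement $(P_0)$ says that $A(\ba)$ is not small. It holds because $L$ is not small and $L/A(\ba)$ is.

Suppose that $(P_f)$ holds and that $(P_{f+1})$ fails for some admissible $\ba$. We construct sequences $\bb_1,\bb_2,\dots$ of length $2^f$ and expressions $\phi_j\in\cD_f$ with two properties. First, each $(\ba,\bb_1,\dots,\bb_j)$ is admissible. Second, the elements $w_j=\phi_j(\bb_j)$ are non-zero, have strictly increasing degrees, and satisfy \eqref{e:commuting}.

Given $\bb_1,\dots,\bb_{j-1}$, apply $(P_f)$ to $\ba'=(\ba,\bb_1,\dots,\bb_{j-1})$. We obtain $\phi_j$ and $\by$ such that $(\ba',\by)$ is admissible and
\[
W=\phi_j\big(\by,A(\ba',\by)\big)
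\]
is not small. Let $i<j$, and let $u$ be a word of length $\leq m$. The sequence $(\ba,\bb_i,\by)$ is admissible, and
\[
[uw_i,W]\subset\big[u\,\phi_i(\bb_i),\ \phi_j\big(\by,A(\ba,\bb_i,\by)\big)\big].
\]
The right-hand side is small, because $(P_{f+1})$ fails for $\ba$. Let $W'\subset W$ be the common kernel of the finitely many maps $\ad(uw_i)$. Then $W/W'$ is small, so $W'$ is not small and is in particular infinite dimensional. It is spanned by pure elements. Choose a non-zero pure $w_j\in W'$ of degree larger than those of the previous $w_i$. We have $w_j=\phi_j(\by,y)$ for some pure $y\in A(\ba',\by)$, and we set $\bb_j=(\by,y)$.

The resulting infinite sequence $w_1,w_2,\dots$ contradicts Lemma~\ref{l:commuting}. Thus $(P_f)$ implies $(P_{f+1})$.
\end{proof}

\section{Growth lemmas for loop models}\label{s:growth}

Let $(\Sym V,d)$ be a minimal algebra and $0<\rho<1$. We say that $V$ is \textbf{critical at $\rho$} if the numbers $\nu_i=\rho^i\dim\bar V^i$ satisfy, for some constants $c,C>0$,
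\begin{align}
\sum_{2^j\leq i<2^{j+1}}\nu_i&\leq C,&&\forall j\geq0,\label{e:blocks}\\
\sum_i\nu_ie^{-\theta i}&\geq c\log(1/\theta)-C,&&\forall\theta\in(0,1].\label{e:divergence}
\end{align}
These conditions only involve dimensions, so that Proposition~\ref{p:fixed} will allow us to transfer them to the invariant part of the homotopy. We shall use the elementary estimate
\begin{equation}\label{e:free}
\log(\Sym F)(t)\leq\frac{F(t)}{1-\rho},\qquad\forall t\in[0,\rho],
\end{equation}
valid for $F=F^{\geq1}$. It follows from $\log(1+x)\leq-\log(1-x)\leq x/(1-\rho)$ for $0\leq x\leq\rho$.

\subsection{The ranks of the homotopy groups}
The first half of the next proof is a weighted form of an argument of F\'elix and Halperin \cite{FH}. The second half adapts to minimal modules the submultiplicativity argument that Anick \cite{Anick} used for finitely generated algebras. Related estimates appear in \cite{Lam98,FHT09}.

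\begin{lem}\label{l:critical}
If $(\Sym V,d)$ is the minimal model of a closed, simply connected, rationally hyperbolic manifold $M$, then $V$ is critical at $\rho=e^{-\alpha(M)}$.
\end{lem}

\begin{proof}
The series $V(t)$ has radius of convergence $\rho$. By \eqref{e:free}, so does $(\Sym\bar V)(t)$.

\emph{Proof of \eqref{e:blocks}.} Set $m=\dim M$ and $K=m2^m(m+1)!$, and fix $0<t<\rho$. For $k\geq2$, let $U_k$ be the sum of the spaces $V^i$ with $k\leq i\leq2k-2$, and let $u_k=U_k(t)$. Consider the quotient minimal algebra $\Sym V^{\geq k}=\Sym V/(V^{<k})$. For degree reasons $U_k$ consists of cocycles in it. By (M1), $\Sym^{m+1}U_k$ consists of coboundaries.

Let $\pi:\Sym V^{\geq k}\to\Sym U_k$ be the algebra map that kills the generators of degree $>2k-2$, and let $\pi_j$ be its component in $\Sym^jU_k$. The map $\pi d$ vanishes on every monomial that does not contain exactly one such generator. Therefore
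\[
\Sym^{m+1}U_k=\sum_{j=2}^{m+1}\Sym^{m+1-j}U_k\cdot\pi_jd(V^{\geq k}).
\]
If $\pi_jd(V^l)\neq0$, then $jk\leq l+1\leq j(2k-2)$, and so $V^l\subset U_{jk-1}$. It follows that
\[
(\Sym^{m+1}U_k)(t)\leq\sum_{j=2}^{m+1}u_k^{m+1-j}\,u_{jk-1}.
\]
Suppose that $u_k\geq K$. Each basis vector of $U_k$ contributes at most $1$ to $u_k$. Counting the products of distinct basis vectors, we find
\[
(\Sym^{m+1}U_k)(t)\geq\frac{u_k(u_k-1)\cdots(u_k-m)}{(m+1)!}\geq\frac{u_k^{m+1}}{2^m(m+1)!}.
\]
Hence $u_{jk-1}\geq u_k^j/K\geq K$ for some $j\geq2$. Since $jk-1>k$, iteration yields infinitely many indices $k'$ with $u_{k'}\geq K$. This contradicts $V(t)<\infty$. So $u_k<K$ for all $k$. Letting $t\to\rho$ and taking $k=2^j+1$ gives \eqref{e:blocks}.

\emph{Proof of \eqref{e:divergence}.} Write $P(t)=(\Sym\bar V)(t)=\sum h_jt^j$ and $a_l=\dim\HH^l(M)$. The model of the based path fibration of $M$ is a minimal module $\cP=\Sym V\otimes\Sym\bar V$ whose cohomology is $\Q$ in degree $0$, see \cite[Section~16]{FHT}. For $n\geq1$, consider the submodule $\cP_n=\Sym V\otimes(\Sym\bar V)^{<n}$. The group $\HH^i(\cP/\cP_n)$ vanishes for $i<n$, and is isomorphic to $\HH^{i+1}(\cP_n)$ for $i\geq n$. By Lemma~\ref{l:module}(a),
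\[
\HH(\cP/\cP_n)(t)\preceq\Phi_n(t):=\sum_{j<n<j+l}h_ja_l\,t^{j+l-1},
\]
and $\Phi_n$ is a polynomial. Lemma~\ref{l:module}(b), applied to $\cP/\cP_n$, gives
\[
P(t)\preceq\sum_{j<n}h_jt^j+\Phi_n(t)P(t).
\]
If $\Phi_n(\rho)<1$, then $\Phi_n(t)<1$ for some $t>\rho$, and this inequality bounds the partial sums of $P(t)$. That is impossible, so $\Phi_n(\rho)\geq1$ for all $n\geq1$. Multiplying by $e^{-\theta n}$ and summing over $n$, we get
\[
\frac1{e^\theta-1}\leq P(\rho e^{-\theta})\sum_ll\,a_l\,\rho^{l-1}.
\]
Taking logarithms and using \eqref{e:free} gives \eqref{e:divergence}.
\end{proof}

\subsection{The cohomology of the loop model}
The next proposition makes no finiteness assumption on $\HH(\Sym W)$. This matters, because the algebra in (M3) can have infinite dimensional cohomology.

\begin{prop}\label{p:growth}
Let $(\Sym W,d)$ be a minimal algebra such that $W$ is critical at $\rho=e^{-\alpha}$. There are $C,\epsilon>0$ such that, for all sufficiently large $n$,
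\[
e^{\alpha n-n^{1-\epsilon}}\leq\sum_{i\leq n}\dim\HH^i(\cL(W))\leq n^Ce^{\alpha n}.
\]
\end{prop}

\begin{proof}
Set $\nu_i=\rho^i\dim\bar W^i$. The letter $C$ denotes constants independent of $n$, and $n$ is always assumed to be large. Summing \eqref{e:blocks} over dyadic blocks, for $r\geq1$ and $0<\theta\leq1$ we have
\begin{equation}\label{e:moments}
\sum_{i\leq r}\nu_i\leq C\log(2r),\qquad
\sum_i\nu_ie^{-\theta i}\leq C\log\frac2\theta,\qquad
\sum_ii^2\nu_ie^{-\theta i}\leq\frac C{\theta^2}.
\end{equation}
By \eqref{e:free}, this implies
\begin{equation}\label{e:polynomial}
(\Sym W)(\rho e^{-\theta})\leq(2/\theta)^C,\qquad(\Sym\bar W)(\rho e^{-\theta})\leq(2/\theta)^C.
\end{equation}
With $\theta=1/n$ we obtain $\dim\cL(W)^{\leq n}\leq n^C\rho^{-n}$. This proves the upper bound.

For the lower bound, set
\[
N=\lceil\log^2n\rceil,\qquad\theta=n^{-1/3},\qquad G(\eta)=\sum_{i>N}\nu_ie^{-\eta i}.
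\]
With the numbers $\beta_{i,k}=\beta^N_{i,k}$ of \eqref{e:beta}, defined for $W$, consider
\[
Z(\eta,y)=\sum_{i,k}\beta_{i,k}\,\rho^ie^{-\eta i}y^k.
\]

\emph{Step 1: for $\theta/2\leq\eta\leq2\theta$ and $0<y\leq3n$,}
\begin{equation}\label{e:partition}
\big|\log Z(\eta,y)-y\,G(\eta)\big|\leq C\log n.
\end{equation}
Put $t=\rho e^{-\eta}$ and $F=\sum_ky^k\,\Sym^k(\bar W^{>N})(t)$. Apply Lemma~\ref{l:module} to each module $\Sym W\otimes\Sym^k(\bar W^{>N})$, multiply by $y^k$, and sum over $k$. This gives
\[
\frac F{(\Sym\bar W)(t)}\leq Z(\eta,y)\leq F\cdot(\Sym W)(t).
\]
The two correction factors do not depend on $y$, and by \eqref{e:polynomial} they are at most $n^C$. The number $F$ is a product with one factor $1+yt^i$ or $(1-yt^i)^{-1}$ for each basis vector of $\bar W^i$, $i>N$. Since $\rho^N$ tends to zero faster than any power of $1/n$, we have $yt^i\leq1/2$ for $i>N$, and
\[
|\log F-y\,G(\eta)|\leq\sum_{i>N}(yt^i)^2\dim\bar W^i\leq y^2\rho^NG(\eta)\leq1.
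\]
This proves \eqref{e:partition}.

\emph{Step 2: the choice of $y$.} By \eqref{e:divergence}, $\sum_i\nu_ie^{-\theta i}\geq\frac c3\log n-C$. By \eqref{e:moments}, the terms with $i\leq n^\delta$ contribute at most $C\log(2n^\delta)$. Hence there is $\delta\in(0,1/6)$, independent of $n$, such that the terms with $i>n^\delta$ have sum at least $1$. As $n^\delta>N$, we get
\[
\mu:=-G'(\theta)=\sum_{i>N}i\,\nu_ie^{-\theta i}\geq n^\delta.
\]
We fix $y=n/\mu$, so that $y\leq n^{1-\delta}$.

\emph{Step 3: concentration.} Give the pair $(i,k)$ the probability
\[
\beta_{i,k}\,\rho^ie^{-\theta i}y^k/Z(\theta,y).
\]
For $\xi=\pm n^{-5/6}$, estimate \eqref{e:partition}, Taylor's formula and \eqref{e:moments} give
\begin{align*}
\log\mathbb E\big[e^{\xi(i-n)}\big]
&=\log Z(\theta-\xi,y)-\log Z(\theta,y)-\xi y\mu\\
&\leq y\big(G(\theta-\xi)-G(\theta)+\xi G'(\theta)\big)+C\log n\\
&\leq Cy\xi^2\theta^{-2}+C\log n\ \leq\ C\log n.
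\end{align*}
In the same way,
\[
\log\mathbb E\big[e^k\big]=\log Z(\theta,ey)-\log Z(\theta,y)\leq(e-1)y\,G(\theta)+C\log n\leq Cn^{1-\delta}\log n.
\]
Set $\Delta=n^{5/6}\log^2n$ and $k_0=\lceil n^{1-\delta}\log^2n\rceil$. By Markov's inequality, the event $\{|i-n|\leq\Delta,\ k\leq k_0\}$ has probability at least $1/2$. On this event $\rho^ie^{-\theta i}y^k\leq\rho^{n-\Delta}n^{k_0}$. Moreover $Z(\theta,y)\geq\beta_{0,0}=1$. Therefore
\[
\sum_{i\leq n+\Delta,\ k\leq k_0}\beta_{i,k}\geq\tfrac12\,e^{\alpha(n-\Delta)}\,n^{-k_0}.
\]

\emph{Step 4: return to $\cL(W)$.} By \eqref{e:moments}, $\log(1+\dim\bar W^{\leq N})\leq C\log^2n$. Lemma~\ref{l:transfer} now yields
\[
\log\sum_{i\leq n+\Delta}\dim\HH^i(\cL(W))\geq\alpha(n-\Delta)-Cn^{1-\delta}\log^4n.
\]
Apply this with $n$ replaced by $\lfloor n-n^{5/6}\log^2n\rfloor$. The lower bound follows, with $\epsilon=\delta/2$.
\end{proof}

\section{Proofs of the main results}\label{s:proofs}

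\subsection{Proof of Theorem~\ref{t:main}}
Neither $\pi_*(M)^I$ nor the homotopy type of $\Lambda(M;I)$ changes under a homotopy of $I$. By Section~\ref{s:variational} we may thus assume that $I$ has finite order. Since $M$ is simply connected, $I$ induces a well-defined automorphism of finite order of $\pi_*(\Omega M)\otimes\C$. This Lie algebra has finite depth by (M2), so Proposition~\ref{p:fixed} gives \eqref{e:homotopy}.

Let $(\Sym V,d)$ be the minimal model of $M$, let $(\Sym W,d)$ be the minimal algebra that (M3) associates with $I$, and let $\rho=e^{-\alpha}$. By Lemma~\ref{l:critical}, $V$ is critical at $\rho$. Condition \eqref{e:blocks} passes to $W$, because $\dim W^i\leq\dim V^i$. By \eqref{e:homotopy}, there is a constant $C'$ such that
\[
\bar V(t)\leq C'\,\bar W(t)+C',\qquad\forall t\in[\rho/e,\rho).
\]
Hence \eqref{e:divergence} passes to $W$ as well, and $W$ is critical at $\rho$. Proposition~\ref{p:growth} and (M3) give \eqref{e:homology}.\hfill\qed

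\subsection{Proof of Theorem~\ref{t:geodesics}}
We need Gromov's bound on the energy required to represent a homology class \cite{Gromov}. It is usually stated for loops, so we go through his argument for invariant curves.

\begin{lem}\label{l:gromov}
Let $(M,g)$ be closed and simply connected. There is $\kappa>0$ such that, for every isometry $I$ and every $i\geq0$, the inclusion $\{E\leq\kappa^2(i+1)^2\}\hookrightarrow\Lambda(M;I)$ induces a surjection on $\HH_i$.
\end{lem}

\begin{proof}
Let $\{\zeta_z\}_{z\in K}$ be a continuous family of paths in $M$, where $K$ is a compact polyhedron of dimension $\leq i$. It is enough to deform it, keeping the endpoints of each path fixed, to a family of $\kappa(i+1)$-Lipschitz paths. Indeed, replacing these by broken geodesics with many equidistant break points gives a continuous family of $W^{1,2}$ paths with the required energy.

Fix a smooth triangulation of $M$. As $M$ is simply connected, there is a smooth homotopy $f_s$ from $f_0=\id$ to a map $f_1$ that is constant near the $1$-skeleton. Let $Y_r\subset M^{r+1}$ be the set of points $(x_0,\dots,x_r)$ in which any two consecutive entries lie in a common simplex. It is a subcomplex for the product cell structure, and its points can be seen as piecewise linear paths.

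Define $\varphi:M\to M$ by replacing each barycentric coordinate $x_v$ with
\[
\max\big\{x_v-\tfrac1{2\dim M+2},\,0\big\}
\]
and normalizing. If $x'$ is close enough to $x$, uniformly in $x$, then $\varphi(x')$ lies in the smallest simplex containing $x$. So for large $r$ the points $\varphi(\zeta_z(j/r))$ define a map $K\to Y_r$, and a linear homotopy joins $\zeta_z$ to the corresponding piecewise linear path. By cellular approximation we push this map into the $i$-skeleton of $Y_r$, with each point remaining in the smallest closed cell that contains it. We obtain paths $(x_0(z),\dots,x_r(z))$ in which at most $i$ entries are not vertices.

During these deformations each endpoint stays in the smallest simplex containing its initial position. Hence $\zeta_z$ is homotopic with fixed endpoints, continuously in $z$, to the concatenation of five paths: a linear segment, a track of $f_s$, the image of $(x_0(z),\dots,x_r(z))$ under $f_1$, a reversed track of $f_s$, and a linear segment.

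Choose a continuous function $\psi:M\to[0,1]$ that vanishes at the vertices and equals $1$ outside a small neighborhood of them. If the neighborhood is small enough, $f_1$ is constant on every linear segment $[x,x']$ with $\psi(x)+\psi(x')<1$. Run through $f_1([x_{j-1},x_j])$ in time $\psi(x_{j-1})+\psi(x_j)$, and through each of the other four paths in time $1$. The total time is at most $2i+4$, and the speed is bounded by a constant that only depends on $g$, $f_s$ and the triangulation. It remains to rescale the time interval to $[0,1]$.
\end{proof}

Let now $I$ be non-degenerate. Near a critical point of positive energy, the critical set of $E$ is the curve formed by the time translates of that point. By the Palais--Smale condition, the critical set in $\{E\leq T^2\}$ thus consists of $\fix(I)$ and finitely many non-degenerate critical circles. Each circle comes from a closed invariant geodesic, and its local homology has rank at most $2$.

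Let $\ell$ be the length of the shortest closed geodesic of $(M,g)$. Two shifts of the same oriented closed geodesic differ by a multiple of its length. So each closed invariant geodesic accounts for at most $2(T/\ell+1)$ of these circles. By Lemma~\ref{l:gromov} and the Morse inequalities,
\begin{align*}
\sum_{i\leq T/\kappa-1}\dim\HH_i(\Lambda(M;I))
&\leq\dim\HH_*(\{E\leq T^2\})\\
&\leq\dim\HH_*(\fix(I))+4(T/\ell+1)\,N_I(T).
\end{align*}
Theorem~\ref{t:main} then gives $\liminf_{T\to\infty}T^{-1}\log N_I(T)\geq\alpha/\kappa$, and we can take $h=\alpha/(2\kappa)$.\hfill\qed

\subsection{Proof of Corollary~\ref{c:classes}}
Let $I$ be a deck transformation of the universal cover $\widetilde M$ that represents the given free homotopy class. An $I$-invariant geodesic with shift $\tau$ projects to a closed geodesic of length $\tau$ in this class. Its Jacobi fields with $I_*Y(t)=Y(t+\tau)$ project to periodic Jacobi fields. Since the metric is bumpy, $I$ is non-degenerate. A geodesic of $M$ has at most $|\pi_1(M)|$ geometrically distinct lifts, so the corollary follows from Theorem~\ref{t:geodesics} applied to $\widetilde M$.\hfill\qed

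\end{document}
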